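\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cn}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tri}{\mathsf{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\kreg}{\kappa_{\mathrm{reg}}}

\title{Singularity of the free energy at the critical point of percolation
and the Ising model above the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The free energy $\kappa(p)$ of percolation is the number of clusters per vertex.
It has been conjectured since the work of Sykes and Essam in 1964 that $\kappa$
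is singular at the critical point $p_c$. We prove this for bond percolation on
$\Zd$ under the triangle condition, and hence for the nearest-neighbor model in
$d\ge11$ and for sufficiently spread-out models in $d>6$. The function $\kappa$
has three derivatives from the left at $p_c$, and to the right of $p_c$ it exceeds
its left Taylor polynomial by a term of exact order $(p-p_c)^3$. The proof compares
$\kappa$ with a memory-$\tau$ version that only detects loops of bounded length.
We also prove that the free energy of the nearest-neighbor Ising model is not twice
differentiable at $\beta_c$ in any dimension $d>4$: the specific heat, averaged over
small intervals on either side of $\beta_c$, stays bounded and jumps.
\end{abstract}

\section{Introduction}
In thermodynamics, a phase transition is a singularity of the free energy. In the
mathematical study of percolation and the Ising model, the critical point is instead
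defined by the appearance of an infinite cluster or of a spontaneous magnetization.
It is not automatic that the free energy is singular there. Above the upper critical
dimension, mean-field theory predicts a weak singularity, namely a finite jump in the
third derivative for percolation and in the second derivative for the Ising model.
Such a jump cannot be read off from the divergence of a susceptibility. It has to be
separated from a regular background of the same order.

In this paper we carry out this separation for both models. For percolation we use a
finite-memory truncation, following an idea from the study of the self-avoiding walk.

\subsection{Motivation and known results}
We begin with the models. Let $d\ge2$, and let $\Omega$ be either
$\{x\in\Zd:\|x\|_1=1\}$ (the nearest-neighbor model) or
$\{x\in\Zd:0<\|x\|_\infty\le L\}$ (the spread-out model). A bond is a pair $\{x,y\}$
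with $y-x\in\Omega$, and in that case we write $x\sim y$. Under $\PP_p$, bonds are open
independently with probability $p$. Let $\mathcal C(o)$ be the cluster of the origin, and put
\[
\theta(p)=\PP_p(o\cn\infty),\qquad p_c=\inf\{p:\theta(p)>0\},\qquad G_p(x)=\PP_p(o\cn x).
\]
The \emph{triangle condition} of Aizenman and Newman \cite{an84} is
\begin{equation}\label{triangle}
\tri:=(G_{p_c}*G_{p_c}*G_{p_c})(o)<\infty.
\end{equation}
Hara and Slade \cite{hs90} proved it by the lace expansion for the spread-out model
with $d>6$ and $L$ large, and for the nearest-neighbor model with $d$ large. Fitzner
and van der Hofstad \cite{fh17} proved it for the nearest-neighbor model with $d\ge11$.

The free energy, or number of clusters per vertex, is
\begin{equation}
\kappa(p)=\EE_p\big[|\mathcal C(o)|^{-1}\big].
\end{equation}
Sykes and Essam \cite{se64} derived the values of several planar critical points from
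the assumption that $p_c$ is the unique singularity of $\kappa$. The critical points
were later established by other means, but the singularity remained a conjecture.
In its usual form the conjecture states that $\kappa$ is not three times differentiable
at $p_c$; see \cite[Chapter~9]{k82} and \cite[Chapter~4]{g99}.

Most known results go in the direction of regularity. The function $\kappa$ is
continuously differentiable on $[0,1]$ \cite{akn87}. For the nearest-neighbor model
it is analytic below $p_c$ \cite{k81,ab87} and above $p_c$ \cite{gp23}, and in two
dimensions it is twice differentiable at $p_c$ \cite{k82}. The closest earlier work in
high dimensions is by Yang and Zhang \cite{yz92}, who showed that any given left
derivative at $p_c$ is finite when $d$ is large enough. For site percolation on the
triangular lattice, a preprint of Zhang \cite{z17} states that the third derivative is
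unbounded near $p_c$. We know of no proof of a singularity in any dimension $d\ge3$.
This is so although many other exponents are known under \eqref{triangle}
\cite{an84,ba91,kn09,h22}; for recent progress on other quantities see \cite{bh26,ghl26}.

Next, consider the nearest-neighbor Ising model on $\Zd$, with weight
$\exp(\beta\sum_b\sigma_b+h\sum_x\sigma_x)$, where $\sigma_{\{x,y\}}=\sigma_x\sigma_y$.
Let $\av{\cdot}_\beta$ be the plus state at $h=0$, and put
\[
m(\beta)=\av{\sigma_o}_\beta,\qquad \beta_c=\inf\{\beta:m(\beta)>0\},\qquad
u(\beta)=\av{\sigma_b}_\beta .
\]
The free energy per site, $F(\beta)=\lim|\Lambda|^{-1}\log Z_\Lambda$ at $h=0$, is
given by $F(\beta)=\log2+d\int_0^\beta u(s)\,ds$. Thus $u'$ is the specific heat, up
to a smooth positive factor. For $d=2$ it diverges by Onsager's solution \cite{o44}.
For $d>4$, Sokal \cite{s79} proved that it is bounded for $\beta<\beta_c$, and the
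mean-field exponents of the susceptibility and of the magnetization were established in
\cite{a82,af86}; see \cite{p26} for recent work on the mass. To our knowledge, it has
not been proved that the specific heat jumps, or that $F$ is non-analytic at $\beta_c$.

Our method comes from the work of Kawamoto \cite{ka23} on the memory-$\tau$
self-avoiding walk in $d>4$, in which only loops of length at most $\tau$ are forbidden.
There the lace expansion coefficient is split into two parts. The loops shorter than
$\tau$ have a $p$-derivative that is bounded uniformly in $\tau$. The longer loops form
a tail of order $\tau^{-(d-2)/2}$, which determines the distance between the two
critical points. We split $\kappa'$ in the same way, but we control two derivatives of
the first part, and we take $\tau$ of order $|p-p_c|^{-1}$. This carries the expansion
across $p_c$. The tail is $o(\tau^{-2})$ at $p_c$, whereas above $p_c$ the loops through
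the infinite cluster make it of order $\tau^{-2}$.

\subsection{Main results}
Our first theorem proves the conjecture on $\kappa$ under the triangle condition.

\begin{thm}\label{thm:perc}
Assume \eqref{triangle}. Then $\kappa$ is three times continuously differentiable on
$[p_c/2,p_c]$, with one-sided derivatives at the endpoints. Let $\kreg$ be its Taylor
polynomial of degree three at $p_c$, taken from the left. There are $c,C>0$ such that,
for all sufficiently small $\eps>0$,
\begin{equation}\label{mainperc}
c\eps^2\le\kappa'(p_c+\eps)-\kreg'(p_c+\eps)\le C\eps^2 .
\end{equation}
In particular, $\kappa(p_c+\eps)-\kreg(p_c+\eps)$ lies between $c\eps^3/3$ and
$C\eps^3/3$, and $\kappa$ is not three times differentiable at $p_c$.
\end{thm}

The singular part is conventionally written as $|p-p_c|^{2-\alpha}$, so this gives the
mean-field value $\alpha=-1$. Together with the analyticity results quoted above, it
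shows that $p_c$ is the unique singularity of $\kappa$ in $(0,1)$ for the
nearest-neighbor model in $d\ge11$.

The second theorem involves no small parameter and holds in every dimension above four.

\begin{thm}\label{thm:ising}
Let $d>4$. Then $u$ is continuously differentiable on $[0,\beta_c]$, and its left
derivative $a$ at $\beta_c$ satisfies
\begin{equation}\label{mainising}
a<\liminf_{\eps\downarrow0}\frac{u(\beta_c+\eps)-u(\beta_c)}{\eps}
\le\limsup_{\eps\downarrow0}\frac{u(\beta_c+\eps)-u(\beta_c)}{\eps}<\infty .
\end{equation}
In particular, $F$ is not twice differentiable at $\beta_c$.
\end{thm}

The statements about the left side of the critical point are essentially those of
\cite{yz92} and \cite{s79}. We prove them in the form that we need. The new statements
are \eqref{mainperc} and \eqref{mainising}.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item Constants $c,C$ are positive, may depend on the model, and may change from line
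to line. They never depend on $\eps$ or $\tau$.
\item For percolation we write $G=G_{p_c}$ and $B=G*G$. Paths are self-avoiding.
\item For a configuration $\omega$, $d_\omega(x,y)\in[0,\infty]$ is the length of a
shortest open path from $x$ to $y$.
\item The configurations $\omega^b$ and $\omega_b$ are obtained by opening and by
closing the bond $b$, and $\nabla_bX(\omega)=X(\omega^b)-X(\omega_b)$.
\end{itemize}

\subsection{The memory-$\tau$ free energy}
For a bond $e$, let $A_e$ be the event that the endpoints of $e$ are joined by an open
path not using $e$. Let $A_e^\tau$ be the event that there is such a path of length at
most $\tau$. We define the \emph{loop function} and its truncation by
\begin{equation}
\Pi_p=\frac12\sum_{e\ni o}\PP_p(A_e),\qquad \Pi_p^\tau=\frac12\sum_{e\ni o}\PP_p(A_e^\tau).
\end{equation}
Opening $e$ lowers the number of clusters by one unless $A_e$ occurs. This leads to the
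identity
\begin{equation}\label{identity}
\kappa'(p)=\Pi_p-\tfrac12|\Omega|\qquad(0<p<1),
\end{equation}
see \cite{akn87} and \cite[Chapter~4]{g99}. Indeed, the integrated form of
\eqref{identity} follows by differentiating the expected number of clusters in a box
and letting the box grow. Uniqueness of the infinite cluster makes $\Pi_p$ continuous.

Replacing $\Pi_p$ by $\Pi_p^\tau$ in \eqref{identity} defines the memory-$\tau$ free
energy. It is a polynomial in $p$, and $0\le\Pi_p^\tau\le\Pi_p$.

\subsection{Outline of the proof}
We use the decomposition
\begin{equation}\label{split}
\kappa'(p)+\tfrac12|\Omega|=\Pi_p^\tau+\big(\Pi_p-\Pi_p^\tau\big),
\qquad p=p_c+\eps,\quad\tau=\lfloor\delta/\eps\rfloor ,
\end{equation}
where $\delta\in(0,1]$ is a constant. The first proposition says that the truncated
term continues the subcritical expansion past $p_c$.

\begin{prp}\label{prp:regular}
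Assume \eqref{triangle}. Then $p\mapsto\Pi_p$ is twice continuously differentiable on
$[p_c/2,p_c]$. Let $Q$ be the polynomial of degree at most two such that
$\Pi_{p_c+\eps}=Q(\eps)+o(\eps^2)$ as $\eps\uparrow0$. For every $\delta\in(0,1]$,
\[
\Pi_{p_c+\eps}^{\lfloor\delta/\eps\rfloor}=Q(\eps)+o(\eps^2)\qquad\text{as }\eps\downarrow0 .
\]
\end{prp}

The second proposition gives the order of the tail.

\begin{prp}\label{prp:tail}
Assume \eqref{triangle}. There are $\delta\in(0,1]$ and $c,C>0$ such that, for all
sufficiently small $\eps>0$,
\[
c\eps^2\le\Pi_{p_c+\eps}-\Pi_{p_c+\eps}^{\lfloor\delta/\eps\rfloor}\le C\eps^2 .
\]
\end{prp}

By \eqref{identity} we have $\kreg'(p_c+\eps)=Q(\eps)-\frac12|\Omega|$, so
\eqref{split} and the two propositions give \eqref{mainperc}. If $\kappa'''(p_c)$
existed, Taylor's theorem would give $\kappa'-\kreg'=o(\eps^2)$ on both sides of $p_c$,
contrary to \eqref{mainperc}. Theorem~\ref{thm:perc} is thus reduced to
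Propositions~\ref{prp:regular} and~\ref{prp:tail}.

For the Ising model we truncate in space: the inverse temperature is raised above
$\beta_c$ only inside a fixed box. The truncated correlations are analytic in $\eps$,
and we show that the remainder is at least $c\eps$, with $c$ independent of the box.
In both models, the lower bound on the remainder is first proved for two distant
vertices, where the relevant diagram is small. It is then transferred to the endpoints
of a bond. This use of an open diagram goes back to \cite{an84}.

\subsection{Organization of the paper}
Section~\ref{sec:inputs} collects the percolation results that we use.
Propositions~\ref{prp:regular} and~\ref{prp:tail} are proved in
Sections~\ref{sec:regular} and~\ref{sec:tail}, respectively. Section~\ref{sec:ising}
proves Theorem~\ref{thm:ising} and is independent of
Sections~\ref{sec:inputs}--\ref{sec:tail}. Section~\ref{sec:notes} lists what remains open.

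\section{The results under the triangle condition}\label{sec:inputs}
We assume \eqref{triangle} in this section and the next two. Besides Russo's formula
and the Harris and BK inequalities \cite{g99}, we use the following results. For a
subgraph $H$ of the lattice, let $\PP_p^H$ denote percolation on $H$, and set
\[
\Gamma_p(n)=\sup_H\PP_p^H\big(d_\omega(o,x)=n\text{ for some }x\big).
\]
We write $o\cn_Su$ if $o$ and $u$ are joined by an open path with all its vertices in $S$.

\begin{thm}\label{thm:inputs}
The following statements hold.
\begin{enumerate}
\item[(a)] {\rm\cite{ab87,an84}} For $p<p_c$, $G_p$ is summable and its Fourier
transform $\hat G_p$ is nonnegative.
\item[(b)] {\rm\cite{akn87}} For every $p$, there is almost surely at most one infinite
cluster.
\item[(c)] {\rm\cite{dt16}} For every finite set $S\ni o$,
\[
p_c\sum_{u\in S}\ \sum_{v\notin S:\,v\sim u}\PP_{p_c}(o\cn_Su)\ge1 .
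\]
\item[(d)] {\rm\cite{kn09}} $\Gamma_{p_c}(n)\le C/n$ for all $n\ge1$.
\end{enumerate}
\end{thm}

Only (d) requires \eqref{triangle}. Note also that $\theta(p_c)=0$, because
$G\ge\theta(p_c)^2$ by (b) and the Harris inequality, while $\|G\|_2^2\le\tri$.

The next two lemmas are standard, and we include the short proofs. The open triangle
bound is from \cite{ba91}, and a diagram close to $\|B\|_3^3$ is bounded by the triangle
in \cite{h22}.

\begin{lmm}\label{lmm:fourier}
We have $\|B\|_3^3\le\tri^2$ and $\sup_y(G*B)(y)\le\tri$. Moreover, $(G*B)(y)\to0$ as
$|y|\to\infty$.
\end{lmm}

\begin{proof}
We use the normalized Lebesgue measure on $[-\pi,\pi]^d$. By (a),
$\|\hat G_p\|_3^3=G_p^{*3}(o)\le\tri$ for $p<p_c$. As $p\uparrow p_c$, $G_p$ increases
to $G\in\ell^2$. Hence $\hat G_p\to\hat G$ in $L^2$ and weakly in $L^3$, and
$\|\hat G\|_3^3\le\tri$. The values of $B$ are the Fourier coefficients of $\hat G^2$,
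so the Hausdorff--Young inequality gives
$\|B\|_3\le\|\hat G^2\|_{3/2}\le\tri^{2/3}$. The values of $G_p*B$ are the Fourier
coefficients of $\hat G_p\hat G^2$. Letting $p\uparrow p_c$, we see that the values of
$G*B$ are those of $\hat G^3\in L^1$. The bound follows, and so does the decay, by the
Riemann--Lebesgue lemma.
\end{proof}

The second lemma is a thinning bound, of a kind used for example in \cite{hn17}.

\begin{lmm}\label{lmm:thin}
Let $E$ be an event with the following property: every $\omega\in E$ has a set of at
most $n$ open bonds such that $E$ still occurs after any of the other bonds are closed.
Then, on any subgraph and for $p\ge p_c$,
\[
\PP_p(E)\le e^{n(p-p_c)/p_c}\,\PP_{p_c}(E).
\]
\end{lmm}

\begin{proof}
Sample $\omega$ from $\PP_p$, and keep each open bond independently with probability
$p_c/p$. The result has law $\PP_{p_c}$. Given $\omega\in E$, it lies in $E$ with
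probability at least $(p_c/p)^n$.
\end{proof}

The lemma applies to the events $\{d_\omega(x,y)\le n\}$ and $\{d_\omega(o,x)=n$ for
some $x\}$, by taking the bonds of a shortest path. Thus, if $0\le p-p_c\le1/n$,
\begin{equation}\label{thinned}
\PP_p\big(d_\omega(x,y)\le n\big)\le e^{1/p_c}G(y-x),\qquad\Gamma_p(n)\le C/n .
\end{equation}

\section{Expansion of the truncated loop function}\label{sec:regular}
In this section we prove Proposition~\ref{prp:regular}. It suffices to treat each bond
$e=\{o,x\}$ separately. We fix $e$, delete it from the lattice, and write
\[
A=A_e,\qquad A^\tau=A^\tau_e,\qquad g(p)=\PP_p(A),\qquad g^\tau(p)=\PP_p(A^\tau).
\]
Let $E_b$ be the event that $b$ lies on an open path from $o$ to $x$, and let $E_b^\tau$
be the event that it lies on such a path of length at most $\tau$. The number
$N=\sum_b\ind_{E_b}$ is an increasing function of the configuration. All errors will be
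controlled by the following lemma.

\begin{lmm}\label{lmm:moment}
$\EE_{p_c}[N^2]<\infty$.
\end{lmm}

\begin{proof}
Let $\tilde N$ be the number of vertices that lie on an open path from $o$ to $x$. Then
$N\le|\Omega|\tilde N$. Suppose that $v$ lies on such a path $\gamma$, and $w$ on such
a path $\gamma'$. Follow $\gamma'$ from $w$ in both directions until it first meets
$\gamma$. Call the two meeting points $s$ and $t$, where $s$ comes first along $\gamma$.
If $w\in\gamma$, we take $s=t=w$.

The points $s,t,v$ cut $\gamma$ into four pieces. Together with the two pieces of
$\gamma'$ from $w$ to $s$ and to $t$, these are six bond-disjoint open paths. We apply
the BK inequality. The sum over $w$ gives $B(t-s)$. The sum over $v$ changes one of the
three factors in $G(s)G(t-s)G(x-t)$ into $B$, according to the position of $v$.
Therefore
\begin{align*}
\EE_{p_c}[\tilde N^2]
&\le2\sum_{z}G(z)B(z)\,(G*B)(x-z)+\sum_zB(z)^2B(x-z)\\
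&\le2\tri^2+\|B\|_3^3\le3\tri^2,
\end{align*}
by Lemma~\ref{lmm:fourier} and H\"older's inequality.
\end{proof}

We first treat the second derivative. For $p_c/2\le p\le p_c$, set
\[
\psi(p)=\sum_{b\ne b'}\EE_p[\nabla_b\nabla_{b'}\ind_A].
\]

\begin{lmm}\label{lmm:second}
The series defining $\psi$ converges absolutely. Suppose that $\tau_j\to\infty$ and
$p_j\to p\in[p_c/2,p_c]$, with $p_c/2\le p_j\le p_c+1/\tau_j$. Then
$\partial_p^2g^{\tau_j}(p_j)\to\psi(p)$.
\end{lmm}

\begin{proof}
Since $A^\tau$ depends on finitely many bonds,
\begin{equation}\label{russo}
\partial_pg^\tau(p)=\sum_b\EE_p[\nabla_b\ind_{A^\tau}],\qquad
\partial_p^2g^\tau(p)=\sum_{b\ne b'}\EE_p[\nabla_b\nabla_{b'}\ind_{A^\tau}].
\end{equation}
We apply dominated convergence to the second sum.

Suppose that $\nabla_b\nabla_{b'}\ind_{A^\tau}(\omega)\ne0$. Then $b$ is pivotal for
$A^\tau$ for at least one state of $b'$, and the same holds with $b$ and $b'$
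exchanged. Hence $E_b^\tau\cap E_{b'}^\tau$ occurs once both bonds are opened. Since
$|\nabla_b\nabla_{b'}\ind_{A^\tau}|\le1$, we obtain, for $p_c/2\le p\le p_c+1/\tau$,
\begin{equation}\label{dominate}
\big|\EE_p[\nabla_b\nabla_{b'}\ind_{A^\tau}]\big|
\le p^{-2}\,\PP_p(E_b^\tau\cap E_{b'}^\tau)\le C\,\PP_{p_c}(E_b\cap E_{b'}).
\end{equation}
The last step is monotonicity when $p\le p_c$, and Lemma~\ref{lmm:thin} with $n=2\tau$
when $p>p_c$. For $p\le p_c$, the same bound holds with $A$ in place of $A^\tau$. The
right-hand side of \eqref{dominate} is summable over $b,b'$ by Lemma~\ref{lmm:moment}.

It remains to prove convergence for fixed $b,b'$. The expectation in \eqref{dominate}
is a signed sum of four probabilities of $A^\tau$, conditioned on the states of $b$ and
$b'$. Let $U^R$ be the event that there is an open path of length $R$ starting at $o$.
For $\tau\ge R$,
\[
A^R\subset A^\tau\subset A\subset A^R\cup U^R .
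\]
The conditional probabilities of $A^R$ and $U^R$ are polynomials in the parameter. At a
parameter $p\le p_c$, those of $U^R$ tend to zero as $R\to\infty$, since $\theta(p)=0$.
We let $j\to\infty$ and then $R\to\infty$ to conclude.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:regular}]
Lemma~\ref{lmm:second} applies to every convergent sequence in the compact interval
$[p_c/2,p_c]$. Hence $\partial_p^2g^\tau\to\psi$ uniformly on that interval. Since
$g^\tau\to g$ pointwise, it follows that $g$ is twice continuously differentiable there,
that $g''=\psi$, and that $\partial_pg^\tau\to g'$.

Next we estimate the tails at $p_c$. On $A\setminus A^\tau$ we have $N>\tau$. By
Lemma~\ref{lmm:moment},
\begin{equation}\label{tail0}
0\le g(p_c)-g^\tau(p_c)\le\PP_{p_c}(N>\tau)=o(\tau^{-2}).
\end{equation}
If $\omega^b\notin E_b$, then $\nabla_b\ind_A(\omega)$ and
$\nabla_b\ind_{A^\tau}(\omega)$ both vanish. If $N(\omega^b)\le\tau$, they are equal.
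By \eqref{russo},
\begin{equation}\label{tail1}
\Big|\partial_pg^\tau(p_c)-\sum_b\EE_{p_c}[\nabla_b\ind_A]\Big|
\le\frac1{p_c}\,\EE_{p_c}\big[N\ind_{\{N>\tau\}}\big]=o(\tau^{-1}).
\end{equation}
In particular, the sum in \eqref{tail1} is the left derivative $g'(p_c)$.

Now let $\tau=\lfloor\delta/\eps\rfloor$, so that $\eps\le1/\tau$. By Taylor's theorem,
there is $p_*\in(p_c,p_c+\eps)$ such that
\[
g^\tau(p_c+\eps)=g^\tau(p_c)+\eps\,\partial_pg^\tau(p_c)
+\tfrac12\eps^2\,\partial_p^2g^\tau(p_*).
\]
By \eqref{tail0}, \eqref{tail1} and Lemma~\ref{lmm:second}, the right-hand side is
\[
g(p_c)+\eps g'(p_c)+\tfrac12\eps^2\psi(p_c)+o(\eps^2)\qquad\text{as }\eps\downarrow0 .
\]
Summing over $e\ni o$ completes the proof.
\end{proof}

\section{Bounds on the long loops}\label{sec:tail}
In this section we prove Proposition~\ref{prp:tail}. Throughout, $p=p_c+\eps<1$ with
$\eps>0$ small.

\subsection{The upper bound}
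Fix any $\delta\in(0,1]$, and let $\tau=\lfloor\delta/\eps\rfloor$ and
$n=\lfloor\tau/2\rfloor$. Delete the bond $e=\{o,x\}$. On $A_e\setminus A_e^\tau$ we
have $2n<d_\omega(o,x)<\infty$. Let $W=\{w:d_\omega(o,w)\le n\}$. Then $W$ contains a
vertex at distance $n$ from $o$. Moreover, some vertex is at distance $n$ from $x$ in
the graph with $W$ removed, because a shortest path of length $n$ from $x$ cannot meet
$W$.

The set $W$, and the distances from $o$ to its vertices, are determined by the bonds
with an endpoint in $W$. Conditioning on these and using \eqref{thinned}, we obtain
\[
\PP_p(A_e\setminus A_e^\tau)\le\Gamma_p(n)^2\le C\eps^2 ,
\]
where $C$ depends on $\delta$. Summing over $e\ni o$ proves the upper bound.

\subsection{The lower bound}
We need two infinite open paths whose starting points are not joined by a short open
path. The first step is to show that the mean-field lower bound on $\theta$ survives the
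removal of a sparse set. Call a finite set $W\subset\Zd$ \emph{sparse} if
\begin{equation}\label{sparse}
|\Omega|\sum_{w\in W}G(w)\le\frac12 .
\end{equation}
A sparse set does not contain $o$. The proof of the next lemma adapts the argument of
Duminil-Copin and Tassion \cite{dt16}. Its point is that \eqref{sparse} involves only
the critical two-point function.

\begin{lmm}\label{lmm:robust}
If $W$ is sparse, then $\PP_p(o\cn\infty\text{ in }\Zd\setminus W)\ge\eps/4$. In
particular, $\theta(p)\ge\eps/4$.
\end{lmm}

\begin{proof}
Let $\Lambda$ be a box containing $W$ and $o$, and let $\vartheta(s)$ be the
$\PP_s$-probability that $o$ is connected to $\Lambda^c$ in $\Zd\setminus W$. Let
$\mathcal S$ be the set of vertices of $\Lambda\setminus W$ that are not connected to
$\Lambda^c$ in $\Zd\setminus W$.

Suppose that $\mathcal S=S\ni o$. A bond $\{u,v\}$ with $u\in S$ and $v\notin S\cup W$
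is pivotal whenever $o\cn_Su$. The event $\{\mathcal S=S\}$ is independent of the bonds
with both endpoints in $S$. Hence Russo's formula gives
\begin{equation}\label{dct}
\vartheta'(s)\ge\sum_{S\ni o}\PP_s(\mathcal S=S)
\sum_{u\in S}\ \sum_{v\notin S\cup W:\,v\sim u}\PP_s(o\cn_Su).
\end{equation}
For $s\ge p_c$, we bound the last probability below by $p_c\PP_{p_c}(o\cn_Su)$. For
$v\in W$ and $u\sim v$, this quantity is at most $G(v)$. By
Theorem~\ref{thm:inputs}(c) and \eqref{sparse}, the inner double sum in \eqref{dct} is
therefore at least
\[
1-|\Omega|\sum_{v\in W}G(v)\ge\frac12 .
\]
Thus $\vartheta'\ge(1-\vartheta)/2$ for $s\ge p_c$, and
$\vartheta(p)\ge1-e^{-\eps/2}\ge\eps/4$. Finally, let $\Lambda\uparrow\Zd$.
\end{proof}

By Lemma~\ref{lmm:fourier}, we can fix a vertex $y\ne o$, independent of $\eps$, such that
\begin{equation}\label{choicey}
2|\Omega|e^{2/p_c}(G*B)(y)\le\frac12 .
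\end{equation}

\begin{lmm}\label{lmm:twoarms}
Let $n=\lfloor1/\eps\rfloor$. Then
$\PP_p\big(n<d_\omega(o,y)<\infty\big)\ge\eps^2/32$.
\end{lmm}

\begin{proof}
Let $W=\{w:d_\omega(y,w)\le n\}$. Suppose that $w\in W$ and $y\cn\infty$. Take an open
path $\gamma$ of length at most $n$ from $y$ to $w$, and an infinite open path from $y$.
Let $z$ be the last vertex of the infinite path that lies on $\gamma$. Then the events
$\{d_\omega(y,z)\le n\}$, $\{d_\omega(z,w)\le n\}$ and $\{z\cn\infty\}$ occur
disjointly. By the BK inequality and \eqref{thinned},
\[
\PP_p(w\in W,\ y\cn\infty)\le e^{2/p_c}B(w-y)\,\theta(p).
\]
Markov's inequality and \eqref{choicey} now give
\begin{equation}\label{notsparse}
\PP_p(W\text{ is not sparse},\ y\cn\infty)
\le2|\Omega|\sum_wG(w)\,\PP_p(w\in W,\ y\cn\infty)\le\frac{\theta(p)}2 .
\end{equation}

Reveal the bonds that have an endpoint within $d_\omega$-distance $n-1$ of $y$, by
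breadth-first search, and let $\mathcal F$ be the resulting $\sigma$-field. It
determines $W$. Given $\mathcal F$, the unrevealed bonds are independent with parameter
$p$, and they include every bond with no endpoint in $W$. The events $\{y\cn\infty\}$
and $\{o\cn\infty\text{ in }\Zd\setminus W\}$ are both increasing in the unrevealed
bonds. When $W$ is sparse, the Harris inequality and Lemma~\ref{lmm:robust} yield
\[
\PP_p\big(y\cn\infty,\ o\cn\infty\text{ in }\Zd\setminus W\,\big|\,\mathcal F\big)
\ge\frac\eps4\,\PP_p(y\cn\infty\mid\mathcal F).
\]
Take expectations and use \eqref{notsparse}. With probability at least
$\eps\theta(p)/8\ge\eps^2/32$, both $o$ and $y$ are connected to infinity and
$o\notin W$. On this event $d_\omega(o,y)>n$, and $d_\omega(o,y)<\infty$ by
Theorem~\ref{thm:inputs}(b).
\end{proof}

It remains to pass from the pair $o,y$ to the endpoints of a bond.

\begin{proof}[Proof of the lower bound in Proposition~\ref{prp:tail}]
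Fix a lattice path from $o$ to $y$, with bonds $b_1,\dots,b_k$, and set $\delta=1/(2k)$.
Let $n=\lfloor1/\eps\rfloor$ and $\tau=\lfloor\delta/\eps\rfloor$. For small $\eps$ we
have $n-k\ge k\tau$. Let $\omega(j)$ be obtained from $\omega$ by opening
$b_1,\dots,b_j$, and put $D_j=d_{\omega(j)}(o,y)$.

Suppose that $n<D_0<\infty$. Since $D_k\le k$, there is $j\in\{1,\dots,k\}$ with
$D_{j-1}-D_j>\tau$. Then $b_j$ is closed in $\omega(j-1)$, and a shortest path from $o$
to $y$ in $\omega(j)$ uses $b_j$. In $\omega(j-1)$, one endpoint of $b_j$ is therefore
connected to $o$ and the other to $y$. Since also $o\cn y$ in $\omega(j-1)$, the two
endpoints are at a finite distance $\ell$ in that configuration. Replacing $b_j$ by a
path of length $\ell$ shows that $D_{j-1}\le D_j-1+\ell$. Hence $\ell>\tau$, that is,
\[
\omega(j-1)\in A_{b_j}\setminus A_{b_j}^\tau .
\]

The law of $\omega(j-1)$ is $\PP_p$ conditioned on $b_1,\dots,b_{j-1}$ being open, and
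so it is at most $p_c^{-k}\PP_p$. By translation invariance,
$\PP_p(A_b\setminus A_b^\tau)\le2(\Pi_p-\Pi_p^\tau)$ for every bond $b$.
Lemma~\ref{lmm:twoarms} thus gives
\[
\frac{\eps^2}{32}\le2k\,p_c^{-k}\big(\Pi_p-\Pi_p^\tau\big).
\]
Since $k$ does not depend on $\eps$, the proof is complete.
\end{proof}

\section{The Ising model}\label{sec:ising}
In this section we prove Theorem~\ref{thm:ising}. The lattice is now nearest-neighbor
with $d>4$. We write $G(x)=\av{\sigma_o\sigma_x}_{\beta_c}$ and
$\av{X;Y}=\av{XY}-\av X\av Y$. The magnetization in a field $h>0$ is $M(\beta,h)$.

We use the Griffiths inequalities, uniqueness of the Gibbs state for $h>0$, and the
following results.

\begin{thm}\label{thm:isinginputs}
The following statements hold.
\begin{enumerate}
\item[(a)] {\rm\cite{fss76}} On a torus of even side, for $h\ge0$, the function
$S(x)=\av{\sigma_o;\sigma_x}$ satisfies $0\le\hat S(k)\le C/(\beta|k|^2)$ for all
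nonzero momenta $k\in(-\pi,\pi]^d$. Moreover, $G\in\ell^2(\Zd)$.
\item[(b)] {\rm\cite{abf87}} There is $c_0>0$ such that $m(\beta_c+\eps)^2\ge c_0\eps$
for small $\eps>0$.
\item[(c)] {\rm\cite{af86}} $M(\beta_c,h)\le Ch^{1/3}$ for $h>0$. In particular,
$m(\beta_c)=0$, and the Gibbs state at $h=0$ is unique for $\beta\le\beta_c$.
\item[(d)] {\rm\cite{ghs70}} For $h\ge0$, the third cumulant of
$\sigma_x,\sigma_y,\sigma_z$ is nonpositive.
\item[(e)] {\rm\cite{l74}, \cite[Section~4.3]{gj87}} For ferromagnetic couplings and
$h\ge0$, let $\sigma,\sigma'$ be independent copies, and put
$t=(\sigma+\sigma')/\sqrt2$ and $q=(\sigma-\sigma')/\sqrt2$. Then
$\av{q_xq_vt_yt_w}\le\av{q_xq_v}\av{t_yt_w}$ for all sites $x,y,v,w$.
\end{enumerate}
\end{thm}

Since $\sigma_x\sigma_y-\sigma'_x\sigma'_y=q_xt_y+t_xq_y$, part (e) gives
\begin{equation}\label{lebh}
0\le\av{\sigma_x\sigma_y;\sigma_v\sigma_w}\le\frac12\sum
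\av{\sigma_{x'};\sigma_{v'}}
\Big(\av{\sigma_{y'};\sigma_{w'}}+2\av{\sigma_{y'}}\av{\sigma_{w'}}\Big),
\end{equation}
where $(x',y')$ and $(v',w')$ run over the orderings of $(x,y)$ and $(v,w)$. Consider in
particular $h=0$, free boundary conditions, and couplings between $0$ and $\beta_c$. Then
\begin{equation}\label{leb0}
0\le\av{\sigma_o\sigma_y;\sigma_v\sigma_w}\le G(v)G(y-w)+G(w)G(y-v).
\end{equation}
The sum of the right-hand side over all bonds $\{v,w\}$ is
\[
\mathcal B(y):=\sum_v\sum_{w\sim v}G(v)G(y-w).
\]
By (a), $\mathcal B(y)$ is finite and tends to zero as $|y|\to\infty$.

\subsection{The left derivative}
For $\beta\le\beta_c$, the expectation of a product of spins is both an increasing limit
(free boundary conditions) and a decreasing limit (plus boundary conditions) of
continuous functions of $\beta$. It is therefore continuous on $[0,\beta_c]$. By
\eqref{leb0} and dominated convergence, $u$ is continuously differentiable on
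$[0,\beta_c]$. Its left derivative at $\beta_c$ is
\begin{equation}\label{defa}
a=\sum_{b'}\av{\sigma_b;\sigma_{b'}}_{\beta_c}<\infty ,
\end{equation}
for any bond $b$.

\subsection{The lower bound}
The next lemma plays the role of Lemma~\ref{lmm:twoarms}. Its proof uses the random
current representation and the switching lemma \cite{ghs70,a82}, with the conditioning
on the cluster of the ghost vertex that is familiar from \cite{af86,dt16}.

\begin{lmm}\label{lmm:kink}
For $\beta\ge\beta_c$ and $y\ne o$,
\[
\av{\sigma_o\sigma_y}_\beta\ge G(y)+m(\beta)^2\big(1-2\beta_c\mathcal B(y)\big).
\]
\end{lmm}

\begin{proof}
Take a box $\Lambda\ni o,y$ with plus boundary conditions, and identify the vertices
outside $\Lambda$ with a ghost vertex $\mathfrak g$. A current $\mathbf n$ assigns a
nonnegative integer to each bond that meets $\Lambda$. It has weight
$\mathrm w(\mathbf n)=\prod_b\beta^{\mathbf n_b}/\mathbf n_b!$, and its sources
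$\partial\mathbf n$ are its vertices of odd degree. Let $Z$ be the total weight of the
sourceless currents, and let $\mathbf P$ be the law of two independent sourceless
currents. For a pair of currents, let $V$ be the set of vertices of $\Lambda$ that are
not connected to $\mathfrak g$ by bonds with $\mathbf n_1+\mathbf n_2>0$.

The switching lemma gives
\begin{align}
\mathbf P(w\notin V)&=\av{\sigma_w}_{\Lambda,\beta}^2,\label{sw1}\\
\av{\sigma_o;\sigma_y}_{\Lambda,\beta}
&=Z^{-2}\sum_{\partial\mathbf n_1=\{o,y\},\ \partial\mathbf n_2=\varnothing}
\mathrm w(\mathbf n_1)\mathrm w(\mathbf n_2)\,\ind_{\{o,y\in V\}}.\label{sw2}
\end{align}
Identity \eqref{sw1} also holds for $w\notin\Lambda$, where both sides equal $1$.

Let $G_\beta^V(o,y)$ be the two-point function on $V$ with free boundary conditions,
taken to be zero unless $o,y\in V$. For a fixed value of $V$, both currents vanish on
the bonds leaving $V$, and the currents inside $V$ are constrained only by their
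sources. Removing the sources $o,y$ therefore divides the corresponding part of
\eqref{sw2} by $G_\beta^V(o,y)$. Hence
\begin{equation}\label{trunc}
\av{\sigma_o;\sigma_y}_{\Lambda,\beta}=\mathbf E\big[G^V_\beta(o,y)\big]
\ge\mathbf E\big[G^V_{\beta_c}(o,y)\big].
\end{equation}

Now fix $V$. In a large box with free boundary conditions, keep the couplings inside $V$
at $\beta_c$, and raise all other couplings from $0$ to $\beta_c$. We integrate
\eqref{leb0} along this interpolation and let the box grow, which gives
\[
G(y)-G^V_{\beta_c}(o,y)\le\beta_c\sum_{w\notin V}\sum_{v\sim w}
\big[G(v)G(y-w)+G(w)G(y-v)\big].
\]
Take the expectation using \eqref{sw1}, and let $\Lambda\uparrow\Zd$. By dominated
convergence, the right-hand side tends to $2\beta_cm(\beta)^2\mathcal B(y)$. With
\eqref{trunc}, this gives
\[
\av{\sigma_o\sigma_y}_\beta-m(\beta)^2\ge G(y)-2\beta_cm(\beta)^2\mathcal B(y).\qedhere
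\]
\end{proof}

We now introduce the truncated state. Let $\Lambda_R=[-R,R]^d$ and
$H_R=\sum_{b\subset\Lambda_R}\sigma_b$. For a product of spins $X$, define
\[
\av X^R_\eps=\frac{\av{Xe^{\eps H_R}}_{\beta_c}}{\av{e^{\eps H_R}}_{\beta_c}},
\qquad\Delta X=\av X_{\beta_c+\eps}-\av X^R_\eps .
\]
Thus $\av\cdot_\eps^R$ is the plus state with couplings $\beta_c+\eps$ inside
$\Lambda_R$ and $\beta_c$ elsewhere. By the Griffiths inequalities, $\Delta X\ge0$. For
fixed $R$ and $X$,
\begin{equation}\label{taylorR}
\av X_\eps^R=\av X_{\beta_c}+\eps\av{X;H_R}_{\beta_c}+O_R(\eps^2).
\end{equation}

The transfer from a distant pair to a bond is provided by an inequality of Lebowitz
\cite{l77}, whose proof we recall.

\begin{lmm}\label{lmm:transfer}
Let $\lambda=\tanh\beta_c$. For every product of spins $X$ and every bond $b$,
\[
\lambda\,\Delta(X\sigma_b)\le\Delta X+\Delta\sigma_b .
\]
\end{lmm}

\begin{proof}
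Work in a finite box with plus boundary conditions. Let $\sigma$ and $\sigma'$ be
independent, with couplings $J\ge J'\ge0$, and write $\sigma'=\sigma\eta$. Then
\[
\big(X(\sigma)-X(\sigma')\big)(1-\sigma_b\sigma_b')=X(\sigma)\,(1-X(\eta))(1-\eta_b).
\]
Given $\eta$, the spins $\sigma$ have the nonnegative couplings $J+J'\eta$. By the first
Griffiths inequality, the expression above has nonnegative expectation. We expand it and
pass to the two infinite-volume states, obtaining
\begin{align*}
\Delta X&\ge\av{X\sigma_b}_{\beta_c+\eps}\av{\sigma_b}^R_\eps
-\av{\sigma_b}_{\beta_c+\eps}\av{X\sigma_b}^R_\eps\\
&=\av{\sigma_b}^R_\eps\,\Delta(X\sigma_b)-\av{X\sigma_b}^R_\eps\,\Delta\sigma_b .
\end{align*}
The claim follows because $\av{\sigma_b}_\eps^R\ge\lambda$ and
$\av{X\sigma_b}^R_\eps\le1$.
\end{proof}

\begin{proof}[Proof of the first inequality in \eqref{mainising}]
Fix $y\ne o$ such that $2\beta_c\mathcal B(y)\le1/2$ and $\mathcal B(y)\le c_0/4$. Fix
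also a lattice path from $o$ to $y$, with bonds $b_1,\dots,b_k$. Lemma~\ref{lmm:kink}
and Theorem~\ref{thm:isinginputs}(b) give
$\av{\sigma_o\sigma_y}_{\beta_c+\eps}\ge G(y)+c_0\eps/2$. By \eqref{leb0},
$\av{\sigma_o\sigma_y;H_R}_{\beta_c}\le\mathcal B(y)$ for every $R$. Hence
\eqref{taylorR} yields
\[
\Delta(\sigma_o\sigma_y)\ge\tfrac14c_0\eps+O_R(\eps^2).
\]
Since $\sigma_o\sigma_y=\sigma_{b_1}\cdots\sigma_{b_k}$, repeated use of
Lemma~\ref{lmm:transfer} and then \eqref{taylorR} gives
\[
\lambda^k\Delta(\sigma_o\sigma_y)\le\sum_{j=1}^k\Delta\sigma_{b_j}
=k\big(u(\beta_c+\eps)-u(\beta_c)\big)
-\eps\sum_{j=1}^k\av{\sigma_{b_j};H_R}_{\beta_c}+O_R(\eps^2).
\]
Divide by $k\eps$, let $\eps\downarrow0$, and then let $R\to\infty$. By \eqref{defa},
\[
\liminf_{\eps\downarrow0}\frac{u(\beta_c+\eps)-u(\beta_c)}\eps
\ge a+\frac{c_0\lambda^k}{4k}.\qedhere
\]
\end{proof}

\subsection{The upper bound}
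We regularize by a magnetic field and use the extrapolation method of \cite{af86}.

\begin{proof}[Proof of the last inequality in \eqref{mainising}]
Let $0<\eps\le1$ and $h=\eps^{3/2}$. We work on a torus $\mathbb T$ of even side,
writing $u(\beta,h)=\av{\sigma_b}$ and $\chi=\partial_hM=\sum_xS(x)$. By
Theorem~\ref{thm:isinginputs}(d), $M$ is concave in $h$ and $S(x)$ is nonincreasing in
$h$. The same inequality bounds $\av{\sigma_o;\sigma_v\sigma_w}$ by $M(S(v)+S(w))$.
Consequently,
\begin{equation}\label{ghs}
\chi\le M/h,\qquad\partial_\beta M\le2dM\chi,\qquad
u(\beta_c,h)\le u(\beta_c,0)+M(\beta_c,h)^2 .
\end{equation}

Put $M_*=M(\beta_c+\eps,h)$ and $\phi(s)=M(\beta_c+\eps-s,\,h+2dM_*s)$. By
\eqref{ghs}, $\phi'\ge2d\chi\,(M_*-\phi)$. Since $\phi(0)=M_*$, it follows that
\begin{equation}\label{extrap}
M_*\le\phi(\eps)=M(\beta_c,\,h+2dM_*\eps).
\end{equation}

Next, sum \eqref{lebh} over the bonds $\{v,w\}$, and use the Cauchy--Schwarz inequality,
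Parseval's identity and Theorem~\ref{thm:isinginputs}(a). Since $d>4$, we obtain, for
$\beta\in[\beta_c,\beta_c+\eps]$,
\[
\partial_\beta u(\beta,h)\le C\big(\|S\|_2^2+M^2\chi\big)
\le C\Big(1+\frac{1}{h^2|\mathbb T|}+\frac{M_*^3}{h}\Big).
\]
We integrate in $\beta$ and use the last inequality in \eqref{ghs} to get
\begin{equation}\label{uupper}
u(\beta_c+\eps,h)-u(\beta_c,0)\le M_*^2
+C\eps\Big(1+\frac{1}{h^2|\mathbb T|}+\frac{M_*^3}{h}\Big).
\end{equation}

Now let the torus grow. All quantities converge, because the Gibbs state is unique for
$h>0$ and at $(\beta_c,0)$. By \eqref{extrap}, monotonicity in the field and
Theorem~\ref{thm:isinginputs}(c), the limiting value of $M_*$ satisfies
$M_*^3\le C(\eps^{3/2}+\eps M_*)$. Thus $M_*\le C\eps^{1/2}$, and the right-hand side of
\eqref{uupper} is at most $C\eps$ in the limit. Finally,
$u(\beta_c+\eps)\le u(\beta_c+\eps,h)$ in infinite volume, by the Griffiths
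inequalities. Hence $u(\beta_c+\eps)-u(\beta_c)\le C\eps$.
\end{proof}

The function $u$ is right-continuous, so the right derivative of $F$ is $d\cdot u$. By
\eqref{mainising}, $u$ is not differentiable at $\beta_c$. This completes the proof of
Theorem~\ref{thm:ising}.

\section{Notes}\label{sec:notes}
We close with the questions that our results leave open.
\begin{itemize}
\item We have not proved that the ratios in \eqref{mainperc} and \eqref{mainising}
converge as $\eps\downarrow0$. For percolation, Proposition~\ref{prp:regular} shows
that convergence is equivalent to the existence of
$\lim_{\eps\downarrow0}\eps^{-2}
(\Pi_{p_c+\eps}-\Pi^{\lfloor1/\eps\rfloor}_{p_c+\eps})$.

\item The lace expansion enters Theorem~\ref{thm:perc} only through \eqref{triangle}.
The theorem will therefore apply to the nearest-neighbor model in $7\le d\le10$ as soon
as the triangle condition is verified there. Our method says nothing about percolation
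in $d\le6$, or about the Ising model in $d=3,4$.

\item By analogy with \cite{ka23}, we expect the critical tail
$\Pi_{p_c}-\Pi_{p_c}^\tau$ to be of order $\tau^{-(d-2)/2}$. This is $o(\tau^{-2})$
exactly when $d>6$, in agreement with \eqref{tail0}. It suggests that $\kappa$ also has
a weaker singularity from the left, in its derivative of order $\lceil d/2\rceil$. We do
not prove this.
\end{itemize}

\end{document}
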